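# McShane's identity in quantum Teichmüller theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that McShane's identity holds between operators in quantum Teichmüller theory, for bordered surfaces of any genus with marked points on the boundary. The main step is a quantum version of the Birman–Series theorem. We deduce an analogue of Mirzakhani's integration formula for traces. We also show that the quantum representation of the mapping class group is contained in a multiple of the regular representation.

## 1. Introduction

Let $\Sigma$ be a compact connected oriented surface with nonempty boundary. Mark finitely many boundary points, at least one on each component and at least three if $\Sigma$ is a disk. Give $\Sigma$ a hyperbolic metric with geodesic boundary in which each marked point is an ideal vertex, and choose a horocycle at each of these. A simple arc $e$ between marked points then has a lambda length $\lambda_e$, the exponential of half its signed length between the horocycles.

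Fix a marked point $p$ and let $W_p$ be the length of its horocycle. Let $\mathcal T_p$ be the set of embedded ideal triangles with a distinguished vertex at $p$ whose opposite side lies in $\partial\Sigma$. For $c\in\mathcal T_p$, let $h_c$ be the horocyclic length at that vertex. Let $\mathcal L_p$ be the set of oriented simple arcs from $p$ to itself, and let $\ell_\beta$ be the length of the closed geodesic homotopic to $\beta\in\mathcal L_p$. In this setting McShane's identity [McS, Mir] reads

$$W_p=\sum_{c\in\mathcal T_p}h_c+\sum_{\beta\in\mathcal L_p}\lambda_\beta^{-1}e^{-\ell_\beta/2};$$

see [Hua, GS]. The terms of the first sum are shadows of boundary geodesics, as in Basmajian's identity [Bas].

Since Mirzakhani used McShane's identity to integrate over moduli space, such identities have been sought in each extension of Teichmüller theory. They were found for Hitchin and positive representations [LM, VY, HS, BGLPW] and for super Riemann surfaces [HPZ], and they have been used to bound volumes in higher rank [Sun]. In each case one must show that a Cantor set contributes nothing. For Basmajian's identity, this is the theorem of Vlamis and Yarmola that the limit set of a subsurface is null in the Frenet curve [VY].

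Here we treat the quantum Teichmüller theory of Chekhov–Fock and Kashaev [CF, Ka1]. One reason to expect an identity is the deformation of Mirzakhani's recursion found in the physics literature [CEMR]. To our knowledge, no quantum McShane identity has been proved before.

We fix $0<\hbar<1$ and summarize the notation, which is explained in §2. Quantization replaces each $\log\lambda_e$ by a self-adjoint operator $u_e$ on a Hilbert space $\mathcal H$. A monomial in the lambda lengths of a triangulation, such as $h_c$, becomes the exponential of a linear combination of the $u_e$. For a positive operator $A$ we write $A[\psi]=\|A^{1/2}\psi\|^2$, and we add and compare positive operators as quadratic forms. Both $W_p$ and $2\cosh(\ell_\beta/2)$ are finite sums of monomials, so $W_p$ and $\ell_\beta$ become self-adjoint operators. The operators $u_\beta$ and $\ell_\beta$ commute.

**Theorem 1.1** (Quantum McShane identity). *For every $\psi$ in the domain of $W_p^{1/2}$,*

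$$W_p[\psi]=\sum_{c\in\mathcal T_p}h_c[\psi]+\sum_{\beta\in\mathcal L_p}e^{-u_\beta-\ell_\beta/2}[\psi].$$

The summands do not commute, and a vector $\psi$ does not determine a hyperbolic metric. So the estimates of Birman and Series [BS] are not available. Instead we subdivide the angle at $p$ repeatedly, which gives a binary tree, and $\psi$ defines a measure $\mathbb P_\psi$ of total mass $W_p[\psi]$ on its branches (§3). The terms of the identity correspond to the branches that change direction finitely often.

**Theorem 1.2.** *The set of branches that change direction infinitely often is $\mathbb P_\psi$-null.*

To prove this, we attach a random hyperbolic structure to each vertex of a random branch, in such a way that consecutive structures differ by a bounded amount on average. We then show that a certain total length decreases faster than these errors can increase it.

The mapping class group $\Gamma$ acts on $\mathcal H$ by a projective unitary representation $\pi$. For $g\in\mathcal T_p\sqcup\mathcal L_p$, let $G_g$ be the corresponding summand in Theorem 1.1 and let $\Gamma_g$ be the stabilizer of $g$. Let $\Pi_g$ be the bounded operator $W_p^{-1/2}G_gW_p^{-1/2}$.

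**Corollary 1.3.** *The representation $\pi$ is contained in a multiple of the projective regular representation. Its commutant therefore has a canonical trace $\operatorname{Tr}_\Gamma$, and every positive $A$ in the commutant satisfies*

$$\operatorname{Tr}_\Gamma(A)=\sum_{[g]\in(\mathcal T_p\sqcup\mathcal L_p)/\Gamma}\operatorname{Tr}_{\Gamma_g}\big(\Pi_g^{1/2}A\,\Pi_g^{1/2}\big).$$

Summing along a tree is the idea of Bowditch's proof for the punctured torus [Bow], and our tree is Mosher's combing [Mos]. The comparison of quantum and classical evolution by coherent states and transport distances is in the spirit of [GP]. The last step is a drift argument of Foster–Lyapunov type.

Our results concern $\mathrm{PSL}(2,\mathbb R)$. We do not treat the quantized spaces of higher rank, and we do not evaluate the traces in Corollary 1.3. Modular duality exchanges $\hbar$ and $1/\hbar$, so the restriction on $\hbar$ omits only the self-dual theory.

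In §§3–4 we construct the tree and identify the summands. Section 5 contains the estimates from classical hyperbolic geometry. The theorems are proved in §6 and the corollary in §7.

## 2. Background

### 2.1. Arcs and corners

See [Pen] for this material. Arcs are simple, nontrivial and taken up to isotopy. The boundary segments between marked points count as arcs and belong to every triangulation. The three sides of a triangle are distinct. The ends of arcs at a marked point are linearly ordered. For a triangulation $T$, the vector $X=(\log\lambda_e)_{e\in T}\in\mathbb R^T$ is a global coordinate on the space of decorated hyperbolic structures.

A *corner* $c$ is the angle of a triangle at one vertex. It has two *sides* $\alpha,\beta$, oriented away from the vertex, and a *base* $\gamma$. Its *width* is the horocyclic length

$$h_c=\frac{\lambda_\gamma}{\lambda_\alpha\lambda_\beta}.$$

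The corner $c^*$ of the same triangle at the far end of $\beta$ satisfies

$$h_ch_{c^*}=\lambda_\beta^{-2}.\tag{2.1}$$

Suppose that $\gamma$ is not a boundary arc. Let $\alpha'$ and $\beta'$ be the other sides of the triangle across $\gamma$, meeting the far ends of $\alpha$ and $\beta$ respectively. Flipping $\gamma$ gives a triangulation $T'$ with a new arc $\delta$. This arc divides $c$ into a corner $c_\alpha$ with sides $\alpha,\delta$ and base $\alpha'$, and a corner $c_\beta$ with sides $\beta,\delta$ and base $\beta'$. The *shear* is

$$x=X_\beta+X_{\alpha'}-X_\alpha-X_{\beta'}.$$

Let $L_\beta\colon\mathbb R^T\to\mathbb R^{T'}$ be the linear map that fixes the common coordinates and sets $X_\delta=X_\alpha+X_{\beta'}-X_\gamma$. By Ptolemy's relation, the true change of coordinates $F$ satisfies

$$(FX)_\delta=(L_\beta X)_\delta+\log(1+e^x).\tag{2.2}$$

It is bi-Lipschitz, and $h_c=h_{c_\alpha}+h_{c_\beta}$. We define $L_\alpha$ by exchanging $\alpha$ and $\beta$, which changes the sign of $x$.

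### 2.2. The quantum dilogarithm

Following [FG], set

$$\varphi(z)=-\frac{\pi\hbar}{2}\int_{\mathbb R+i0}\frac{e^{-itz}\,dt}{\sinh(\pi t)\sinh(\pi\hbar t)},\qquad \theta(z)=\frac1{2\pi\hbar}\int_{-\infty}^z\varphi .$$

The function $\theta$ is holomorphic for $|\operatorname{Im}z|<\pi(1+\hbar)$ and real on $\mathbb R$. It satisfies

$$\theta(x+i\pi\hbar)-\theta(x-i\pi\hbar)=i\log(1+e^x),\qquad \theta(x+i\pi)-\theta(x-i\pi)=i\log(1+e^{x/\hbar}),\tag{2.3}$$

$$\theta(z)+\theta(-z)=\frac{z^2}{4\pi\hbar}+\text{const},\qquad \theta(z)=O(e^{\operatorname{Re}z})\quad\text{as }\operatorname{Re}z\to-\infty .\tag{2.4}$$

The last estimate is uniform on closed substrips. It follows by moving the contour past $t=i$, which is the first pole and is simple because $\hbar<1$.

### 2.3. Quantum Teichmüller theory

For distinct arcs $e,f$ of a triangulation, let $\Lambda(e,f)$ count the pairs of an end of $e$ and an end of $f$ at a common marked point, with sign given by their order. We consider self-adjoint operators satisfying the Weyl form of the relations

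$$[u_e,u_f]=\tfrac{\pi i\hbar}{2}\,\Lambda(e,f).\tag{2.5}$$

We use the same symbol for a linear function on $\mathbb R^T$ and for the corresponding operator, and likewise for its exponential. The shear $x$ of $\gamma$ commutes with $u_e$ for $e\ne\gamma$, and $[u_\gamma,x]=2\pi i\hbar\varepsilon$ with $\varepsilon=\pm1$ [Mul]. Put $\Phi_\beta=e^{-i\varepsilon\theta(x)}$ and $\Phi_\alpha=e^{i\varepsilon\theta(-x)}$.

**Theorem 2.1** ([CF, Ka1, FG]; see also [KN]). *An irreducible representation of (2.5) for one triangulation extends uniquely to a family $(u_e)$ indexed by all arcs, such that (2.5) holds for every triangulation and every flip satisfies*

$$u_\delta=\Phi_\beta(u_\alpha+u_{\beta'}-u_\gamma)\Phi_\beta^{-1}=\Phi_\alpha(u_\beta+u_{\alpha'}-u_\gamma)\Phi_\alpha^{-1}.$$

The two formulas agree by (2.4). They are consistent because the relations among flips are generated by involutions, squares and pentagons [FST], and $e^{i\theta}$ satisfies the pentagon identity. We fix such a family. By the Stone–von Neumann theorem, each mapping class $\phi$ fixing $\partial\Sigma$ gives a unitary $\pi(\phi)$, unique up to a phase, that conjugates $u_e$ to $u_{\phi e}$.

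For real linear functions $y,y'$, the operators $e^ye^{y'}$ and $e^{y+y'}$ agree on Gaussian vectors up to a factor of modulus one. We will use this without comment.

### 2.4. Coherent states

Fix $T$. Choose a Gaussian unit vector for the operators $(u_e)_{e\in T}$, and call its covariance $Q$ a *frame*. Its Weyl translates $e_X$ are indexed by their mean values $X$, which fill an affine subspace of $\mathbb R^T$. For a suitable Lebesgue measure, $\int|e_X\rangle\langle e_X|\,dX=1$ [Fol]. The *Husimi measure* of $\xi\in\mathcal H$ is $\mu_\xi=|\langle e_X,\xi\rangle|^2dX$. For each linear function $y$,

$$\int e^{iy}\,d\mu_\xi=\langle\xi,e^{iy}\xi\rangle\,e^{-Q(y)/2}.\tag{2.6}$$

Thus the law of $y$ is its spectral measure convolved with a Gaussian.

For measures of equal mass, let $d$ be the minimum of $\int|X-Y|$ over all couplings. By Kantorovich duality, $d$ is also the supremum of the difference of the integrals of a bounded $1$-Lipschitz function. Formula (2.6) has two consequences for a pair of frames $Q,Q'$.

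- The two Husimi measures of $\xi$ are at distance at most $C\|\xi\|^2$. Indeed, they become equal when each is convolved with the Gaussian of the other frame.
- If $Q$ and $Q'$ agree on the linear functions that vanish on a vector $k$, the two measures have the same projection to $\mathbb R^T/\mathbb Rk$. They can then be coupled with $X-Y\in\mathbb Rk$.

Up to the action of $\Gamma$ there are finitely many triangulations, and we will use finitely many frames. Constants denoted by $C$ depend only on $\Sigma$, $\hbar$ and these frames.

## 3. The tree of corners

### 3.1. Additivity

Write $\sigma(x)=e^x/(1+e^x)$. For a linear combination $v$ of the $u_e$ with $e\in T$, write $h_c^v=\exp(v+\log h_c)$. The first lemma is a form of the standard formula for the sum of two Weyl exponentials [Wor].

**Lemma 3.1.** *If $v$ does not involve $u_\gamma$, then*

$$h_c^v=h_{c_\alpha}^v+h_{c_\beta}^v\qquad\text{and}\qquad (h_{c_\beta}^v)^{1/\hbar}\le(h_c^v)^{1/\hbar}$$

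*as closed forms. On the domain of $h_c^{1/2}$ we have $h_{c_\beta}^{1/2}=K_\beta(x)h_c^{1/2}$ and $h_{c_\alpha}^{1/2}=K_\alpha(x)h_c^{1/2}$, where $|K_\alpha|^2=\sigma$ and $|K_\beta|^2=1-\sigma$.*

*The functions $K_\alpha$, $K_\beta$, $\kappa_\alpha=\Phi_\alpha^{-1}K_\alpha$ and $\kappa_\beta=\Phi_\beta^{-1}K_\beta$ have bounded derivatives of all orders, and*

$$|\partial^j(\kappa_\beta-1)|\le C_j\,\sigma,\qquad|\partial^jK_\alpha|\le C_j\,\sigma^{1/2}\qquad(j\ge0).\tag{3.1}$$

*Proof.* Take $\varepsilon=1$; the other case is complex conjugate. Represent $\mathcal H$ as vector-valued functions of $x$, with $\log h_c^v=2\pi i\hbar\,d/dx$. Then $(h_c^v)^{s/2}$ is the shift by $i\pi\hbar s$. Its domain consists of the functions that extend holomorphically to $0<\operatorname{Im}z<\pi\hbar s$ with bounded $L^2$ norms on horizontal lines.

By Theorem 2.1, $h_{c_\beta}^v=\Phi_\beta h_c^v\Phi_\beta^{-1}$, and similarly for $\alpha$. This gives the stated formulas with

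$$\kappa_\beta(x)=e^{i\theta(x+i\pi\hbar)},\qquad\kappa_\alpha(x)=e^{-i\theta(-x-i\pi\hbar)}.$$

Their moduli are given by (2.3). By (2.4), the sum $|e^{i\theta(z)}|+|e^{-i\theta(-z)}|$ is bounded above and away from zero on $0\le\operatorname{Im}z\le\pi$. So the form domain of $h_c^v$ is the intersection of the other two.

For $s=1/\hbar$ the multiplier has squared modulus $(1+e^{x/\hbar})^{-1}\le1$, which proves the inequality. The bounds on derivatives follow from (2.4) and Cauchy's estimates. ∎

Let $e,f$ be ends of arcs of $T$ at the same marked point. Define $w^v(e,f)$ to be the sum of $h_c^v$ over the corners between them. A flip divides two corners and merges two pairs of corners. Any two triangulations containing given arcs are connected by flips that fix those arcs. So by Lemma 3.1, $w^v(e,f)$ is the same for all triangulations containing $e$, $f$ and the arcs occurring in $v$. We omit $v$ when it is zero. The operator $W_p$ is the width between the two boundary ends at $p$.

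Let $\beta$ be a loop at $p$. The definition of $\Lambda$ shows that $u_\beta$ commutes with every corner between the two ends of $\beta$. Let $t_\beta$ be the value of $w^{u_\beta}$ on these two ends. Classically, $t_\beta=2\cosh(\ell_\beta/2)$. By (2.1) its first and last terms are inverse to each other, so $t_\beta\ge2$, and the same equation defines the operator $\ell_\beta\ge0$. In an annulus made of two triangles, this is the length operator studied by Kashaev [Ka2].

### 3.2. The tree

Fix a triangulation. Its corners at $p$ are the roots of a forest, which we simply call the tree. Its vertices are pairs $(T,c)$, usually written $c$. If the base of $c$ is a boundary arc, then $c$ is a leaf. Otherwise it has two children, $(T',c_\alpha)$ and $(T',c_\beta)$. We say that the step to $c_\beta$ *keeps* $\beta$ and *creates* $\delta$.

A *branch* is a maximal path from a root. A step is a *turn* if it is the first step, or if it keeps the arc created by the previous step. For $\psi$ in the domain of $W_p^{1/2}$, Lemma 3.1 gives a measure $\mathbb P_\psi$ on branches for which the branches through $c$ have mass $h_c[\psi]$.

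**Lemma 3.2.** *Every oriented arc $e$ starting at $p$ is either a side of a root or is created at exactly one vertex. If $e$ starts in $c$ and is disjoint from a side $\beta$ of $c$, then $w^v(\beta,e)\le h_c^v$ for $v\in\mathbb Ru_\beta$.*

*Proof.* Follow the corners that contain the start of $e$ in their interior. If $c_\beta$ is one of them, then $\delta$ is homotopic to an initial segment of $e$ followed by a subarc of $\beta'$. Hence $i(e,\delta)<i(e,\beta')$. So the number of intersections of $e$ with the arcs other than the base decreases at each step, and the process must stop by creating $e$. It cannot be created elsewhere, since the corners not followed do not contain it.

Only arcs crossed by $e$ are flipped along the way. So a side $\beta$ disjoint from $e$ remains in the triangulation, and the width from $\beta$ to the farther side of the current corner never increases. ∎

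Say that $c$ is *twisting along* its side $\beta$ if $\beta$ is a loop and $c$ lies between its two ends. In that case $c^*$ also lies between them. We call the other corners between the ends of $\beta$ the *middle* corners; there is at least one, since $\alpha\neq\gamma$. We use the following notation:

- $g_c^v$ is the sum of $h^v$ over the middle corners;
- $a=\lambda_\beta h_c=\lambda_\gamma/\lambda_\alpha$ and $r=\log a$;
- $k\in\mathbb R^T$ is the vector whose entry $k_e$ counts the ends of $e$ strictly between the ends of $\beta$.

Since $k_\alpha=k_\gamma$, the function $r$ is invariant under translation along $k$.

**Lemma 3.3.** *Let $c_0,c_1,\dots$ be obtained by keeping $\beta$ at every step.*

1. *If $c_0$ is not twisting along $\beta$, the sequence reaches a leaf within $2|T|$ steps.*
2. *Otherwise the sequence is infinite. For some $m\le2|T|$, advancing $m$ steps is the Dehn twist $D$ about the curve parallel to $\beta$. The maps $L_\beta$ preserve $r$ and $k$. After relabelling by $D$, the composition of $m$ consecutive ones is $X\mapsto X-r(X)k$.*
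3. *In the second case there is $j_0$, depending only on $\Sigma$, such that $h^v_{c_n}+g^v_{c_n}\le h^v_{c_{n-j_0}}$ for $n\ge j_0$ and $v\in\mathbb Ru_\beta$.*

*Proof.* A step changes $T\smallsetminus\{\alpha\}$ into $T'\smallsetminus\{\delta\}$ by replacing $\gamma$ with $\alpha$. That is, it takes the end adjacent to the far end of $\beta$ and slides it along $\beta$ to the start of $\beta$.

In the first case, this removes one end from the interval between the far end of $\beta$ and the boundary. When none remain, the base is a boundary arc.

In the second case, it cyclically permutes the $m$ ends of $T\smallsetminus\{\alpha\}$ lying between the ends of $\beta$. Sliding each of them once is a Dehn twist. Under $L_\beta$ we have $X_\delta=X_{\beta'}-r$, so $r$ is preserved and each slide subtracts $r$ from the coordinate of the arc being slid. This proves (2).

As $j\to\infty$, the arcs $D^{-j}\alpha$ converge to a ray spiralling onto the closed geodesic. No simple arc starts between this ray and the far end of $\beta$, since that interval is one of McShane's gaps [McS]. So the end of $\gamma$ bounding $c^*$ lies in $D^{-j}c$ for large $j$. There are finitely many topological types, so $j$ can be chosen uniformly. Now (3) follows from Lemma 3.2. ∎

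By these two lemmas, the leaves are exactly the elements of $\mathcal T_p$. The infinite branches with finitely many turns are in bijection with $\mathcal L_p$.

## 4. The gap of a loop

**Proposition 4.1.** *Let $c_0$ be twisting along $\beta$, and let $c_n$ be obtained by keeping $\beta$ for $n$ steps. For $\psi$ in the domain of $h_{c_0}^{1/2}$,*

$$\lim_{n\to\infty}h_{c_n}[\psi]=e^{-u_\beta-\ell_\beta/2}[\psi].$$

*Proof.* Put $a_n=h_{c_n}^{u_\beta}$ and $g_n=g_{c_n}^{u_\beta}$, so that

$$t_\beta=a_n+a_n^{-1}+g_n.\tag{4.1}$$

The forms $a_n$ decrease. So the forms $a_n^{-1}$ increase, and they are bounded by $t_\beta$. By the monotone convergence theorem for closed forms [Sim], they converge in the strong resolvent sense to a positive injective operator $A$. Moreover $a_n^{-1}[\psi]\to A[\psi]$ on the form domain of $t_\beta$.

We claim that $a_n[\psi]\to A^{-1}[\psi]$ on the form domain of $a_0$. If $\psi$ lies in the domain of $a_0^{1/(2\hbar)}$, then by Lemma 3.1 the spectral measures of $a_n$ have bounded moments of order $1/\hbar>1$. They converge weakly, so their first moments converge. Such vectors are a core for $a_0^{1/2}$, and all the forms involved are bounded by $a_0$. This proves the claim.

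By Lemma 3.3(3), $g_n[\psi]\to0$. Hence (4.1) shows that the closed form $t_\beta$ is a restriction of the closed form $A+A^{-1}$.

We next show that the two forms have the same domain. Write $g_n=\sum_je^{y_{n,j}}$, and let $f(y)=\pi^{-1/2}\int_y^\infty e^{-s^2}ds$. Since $g_n[\psi]\to0$ on a dense set, the operators $f(y_{n,j})$ converge strongly to $1$. So for any $\psi\in\mathcal H$,

$$\psi_n=\prod_jf(y_{n,j})\;e^{-(\log a_n)^2}\psi\ \longrightarrow\ e^{-(\log A)^2}\psi .$$

The square root of each monomial in (4.1) can be moved through this product until it meets its own factor. Doing so shifts the arguments of the other factors by bounded imaginary amounts. The function $f$ is bounded on horizontal strips, and $e^{y/2}f(y)$ and $e^{\pm y/2-y^2}$ are bounded on $\mathbb R$. Therefore $t_\beta[\psi_n]\le C\|\psi\|^2$.

By lower semicontinuity, the limit of $\psi_n$ lies in the form domain of $t_\beta$. These limits are a core for the form $A+A^{-1}$. Thus $t_\beta=A+A^{-1}$, that is, $|\log A|=\ell_\beta/2$.

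It remains to determine the sign of $\log A$. Starting from $c_0^*$ instead of $c_0$ gives an operator $A'$ with $|\log A'|=\ell_\beta/2$ and $A'^{-1}\le a_0^{-1}$. Since $g_0$ is injective, every nonzero $\psi$ in the form domain of $t_\beta$ satisfies

$$A^{-1}[\psi]+e^{-\ell_\beta/2}[\psi]\le a_0[\psi]+a_0^{-1}[\psi]<t_\beta[\psi].$$

So $A^{-1}[\psi]<e^{\ell_\beta/2}[\psi]$. This fails on a spectral subspace $\{\epsilon\le A\le1\}$, so all these subspaces are zero. Hence $A=e^{\ell_\beta/2}$.

Finally, $u_\beta$ commutes with every $a_n$. So $\log h_{c_n}\to-u_\beta-\ell_\beta/2$ in the strong resolvent sense. The moment argument above, applied to $h_{c_n}$, finishes the proof. ∎

The right side of Theorem 1.1 is therefore the mass of the branches with finitely many turns. In particular,

$$\sum_gG_g[\psi]\le W_p[\psi].\tag{4.2}$$

## 5. A decreasing length

In this section all quantities are classical functions of $X\in\mathbb R^T$.

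Let $(T,c)$ be a vertex of the tree. We assign a weight to each end of an arc. An end at $p$ has as its weight the width of the smallest interval containing both that end and $c$. An end at $q\ne p$ has weight $W_q$. Let $B_c(e)$ be $\lambda_e^2$ times the weights of the two ends of $e$, and set

$$V_c=\sum_{e\in T\smallsetminus\{\gamma\}}\log\big(1+B_c(e)\big)\ge0,$$

where $\gamma$ is the base of $c$. This function is Lipschitz, with a constant depending only on $\Sigma$. One can think of $\log B_c(e)$ as the length of $e$ after discarding the end portions that lie in a cusp or run alongside $c$.

**Lemma 5.1.** *If $B_{c_\beta}(\beta)\ge3$ and $B_{c_\beta}(\delta)\ge3$, then*

$$V_{c_\beta}\le\sum_{e\in T\smallsetminus\{\gamma\}}\log\big(1+B_{c_\beta}(e)\big)-\log B_{c_\beta}(\beta)+\log4\le V_c-\log B_{c_\beta}(\beta)+\log 4.$$

*Proof.* Write $h=h_{c_\beta}$ and $B=B_{c_\beta}$. Let $w_1$ and $w_2$ be the weights of the ends of $\beta'$ next to the far ends of $\beta$ and $\delta$. The weights of adjacent ends differ by at most the width of the corner between them. So (2.1) gives

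$$B(\beta)\le\lambda_\beta^2hw_1+1,\qquad B(\delta)\le\lambda_\delta^2hw_2+1.$$

Since $\lambda_{\beta'}=h\lambda_\beta\lambda_\delta$, we obtain

$$B(\beta')\ge(B(\beta)-1)(B(\delta)-1)\ge\tfrac14B(\beta)\,(1+B(\delta)).$$

The set $T'\smallsetminus\{\beta'\}$ is obtained from $T\smallsetminus\{\gamma\}$ by replacing $\beta'$ with $\delta$. This gives the first inequality. The second holds because no weight increases when the corner shrinks. ∎

A branch may twist for a very long time. For such stretches we need a version of $V_c$ that ignores the amount of twisting. For a twisting corner, put $z=\max(0,\log(g_c/h_c))$.

**Lemma 5.2.** *Let $c$ be twisting along $\beta$, and put $R=1+|r|+z$. There is a Lipschitz function $U_c$, depending only on the topological type of $(T,c,\beta)$ and invariant under translation along $k$, with the following properties.*

1. *$U_c\le V_c+C_0R$.*
2. *If $B_{c_\alpha}\ge3$ on both sides of $c_\alpha$, then $V_{c_\alpha}\le U_c-\log B_{c_\alpha}(\alpha)+C_0R$.*

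*Here $C_0$ depends only on $\Sigma$.*

*Proof.* Let $o$ be the third corner of the triangle containing $c$ and $c^*$. Let $o'$ and $c'$ be the corners adjacent across $\gamma$ to $o$ and $c^*$ respectively. Then $c'$ is a middle corner, and $o'$ is a middle corner exactly when $o$ is. The formula for widths gives

$$h_o=e^xh_{o'},\qquad h_{c_\alpha}\le e^xh_c=a^2h_{c'},\qquad e^x\le a^2e^z.\tag{5.1}$$

Let $\omega$ be the total width of the middle corners other than $o$. Define modified weights as follows.

- An end strictly between the ends of $\beta$ has modified weight $\omega$.
- For any other end at $p$, take the smallest interval containing it and both ends of $\beta$. Add the widths of the corners in this interval, omitting $o$ and the middle corners.
- For an end at $q\neq p$, add the widths of all corners at $q$ other than $o$.

Define $U_c$ by the formula for $V_c$, using the modified weights. Translation by $sk$ multiplies $\lambda_e^2$ by $e^{2sk_e}$. Apart from $o$, it multiplies the width of each middle corner by $e^{-2s}$ and fixes the width of every other corner. So $U_c$ is invariant.

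Every original weight at $p$ is at least $h_c$. We also have $\omega\le e^zh_c$ and $h_{c^*}=a^{-2}h_c$. So each modified weight is at most $e^z+a^{-2}$ times the original one. This proves (1).

For (2), consider an end of an arc other than $\gamma$. Let $w$ be its weight for $c_\alpha$ and $w^*$ its modified weight. If the end is of the first kind, (5.1) gives

$$w\le g_c+h_{c_\alpha}\le(1+e^x+a^2)\,\omega.$$

For the other two kinds, the interval defining $w^*$ contains $o'$ whenever it contains $o$, because it is not bounded by an end of $\gamma$. Hence $w\le(1+e^x+e^z)w^*$. In all cases $w\le e^{CR}w^*$. Now apply the first inequality of Lemma 5.1 with $\alpha$ and $\beta$ exchanged. ∎

## 6. McShane's identity

Fix $\psi$ with $W_p[\psi]=1$. Write $\mathbb P=\mathbb P_\psi$, $\xi_c=h_c^{1/2}\psi$ and $\mathbb P(c)=\|\xi_c\|^2$. Lemma 3.1 gives $\xi_{c_\alpha}=K_\alpha\xi_c$ and $\xi_{c_\beta}=K_\beta\xi_c$. We first estimate how far such a splitting moves the Husimi measure.

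**Lemma 6.1.** *Let $f_1,f_2$ be smooth functions of a shear $x$, with bounded derivatives of all orders and with $|f_1|^2+|f_2|^2=1$. Then*

$$d(\mu_\xi,\ \mu_{f_1\xi}+\mu_{f_2\xi})\le C\|\xi\|^2,$$

*where $C$ also depends on the bounds on the derivatives. For $(f_1,f_2)=(\kappa_\beta,K_\alpha)$, the distance is at most $C\|K_\alpha\xi\|^2$.*

*Proof.* Let $\phi$ be bounded and $1$-Lipschitz, and put $\hat\phi=\int\phi(X)|e_X\rangle\langle e_X|\,dX$. The difference of the two integrals of $\phi$ is $\sum_i\langle f_i\xi,[\hat\phi,f_i]\xi\rangle$. We have

$$[\hat\phi,f]=\iint\big(\phi(X)-\phi(Y)\big)\langle e_X,fe_Y\rangle\,|e_X\rangle\langle e_Y|\,dX\,dY.$$

Choose a Schrödinger representation in which the frame is standard and $x$ is an affine function of the first coordinate. Gaussian decay and integration by parts give

$$|\langle e_X,f_ie_Y\rangle|\le C_n(1+|X-Y|)^{-n}\qquad\text{for every }n.$$

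Schur's test then gives the first estimate.

For the second, replace $\kappa_\beta$ by $\kappa_\beta-1$ inside the commutator. Use (3.1) and the fact that $\log\sigma$ is Lipschitz. The kernel bound gains a factor $\sigma(x(X))^{1/2}\sigma(x(Y))^{1/2}$ for $\kappa_\beta-1$, and a factor $\sigma(x(Y))^{1/2}$ for $K_\alpha$. By (2.6),

$$\int\sigma(x)\,d\mu_\eta\le C\|\sigma(x)^{1/2}\eta\|^2=C\|K_\alpha\eta\|^2$$

for every $\eta$. Apply this with $\eta=\xi$ and $\eta=\kappa_\beta\xi$. Since $|\kappa_\beta|\le1$, Schur's test bounds both terms by $C\|K_\alpha\xi\|^2$. ∎

Fix an integer $N>2|T|+j_0+C_0$. The *age* of a vertex is the number of steps since the last turn; roots have age zero. By Lemma 3.3, a vertex of age at least $N$ is twisting along the side that has been kept.

**Lemma 6.2.** *There is a random branch $(T_n,c_n)$ of law $\mathbb P$, together with random points $X_n\in\mathbb R^{T_n}$, such that the law of $X_n$ restricted to the event $c_n=c$ is a Husimi measure of $\xi_c$. The points can be chosen so that the following errors $\nu_n$ are controlled.*

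1. *If $c$ has age less than $N$, put $\nu_n=|X_{n+1}-FX_n|+|X_{n+1}-LX_n|$, where $L$ is $L_\alpha$ or $L_\beta$ according to the side kept. Then $\mathbb E[\nu_n;\,c_n=c]\le C\,\mathbb P(c)$.*
2. *If $c$ has age at least $N$, with kept side $\beta$, put $\nu_n=\operatorname{dist}(X_{n+1}-L_\beta X_n,\mathbb Rk)$ when $\beta$ is kept again, and $\nu_n=|X_{n+1}-FX_n|$ otherwise. Then $\mathbb E[\nu_n;\,c_n=c]\le C\,\mathbb P(c_\alpha)$.*

*Proof.* Choose a standard frame for each topological type of $(T,c)$, and use it at ages up to $N$. At greater ages, transport the previous frame by $L_\beta$, but return to the standard frame at ages $N+m,N+2m,\dots$. Only finitely many frames occur. It suffices to couple the measure at each vertex with the sum of the measures at its children, since these couplings define a Markov chain.

Let primes denote Husimi measures for $T'$. If the frame is transported by $L_\beta$, Theorem 2.1 gives

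$$\mu'_{K_\beta\xi}=(L_\beta)_*\mu_{\kappa_\beta\xi},\tag{6.1}$$

and similarly for $\alpha$. By (2.2), (2.6) and $|\kappa_\beta|^2=(1+e^x)^{-1}$,

$$\int|FX-L_\beta X|\,d\mu_{\kappa_\beta\xi}\le C\|\xi\|^2.$$

Lemma 6.1 for $(\kappa_\alpha,\kappa_\beta)$, followed by a change of frame, now proves (1).

This argument shows that $d(F_*\mu_\eta,\ \mu'_{K_\alpha\eta}+\mu'_{K_\beta\eta})\le C\|\eta\|^2$ for every $\eta$. Applying Lemma 6.1 to $(K_\alpha,K_\beta)$ in $T'$, we deduce

$$d(F_*\mu_\eta,\ \mu'_\eta)\le C\|\eta\|^2.\tag{6.2}$$

For (2), use the second estimate of Lemma 6.1, and note that $\|K_\alpha\xi_c\|^2=\mathbb P(c_\alpha)$. Transport the part $\mu_{\kappa_\beta\xi_c}$ by (6.1) and the part $\mu_{K_\alpha\xi_c}$ by (6.2). By Lemma 3.3(2), a frame transported through $m$ steps agrees with the standard frame on the linear functions vanishing on $k$. So the return to the standard frame moves the point only along $k$. ∎

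We next show that a small value of $B_c(\beta)$ is paid for by a term of the identity. Let $\beta$ be a side of $c$. If $\beta$ is a loop, put $G_{c,\beta}=e^{-u_\beta-\ell_\beta/2}$. Otherwise, let $G_{c,\beta}$ be the width of the leaf reached from $c$ by keeping $\beta$.

**Lemma 6.3.** *For every $M$,*

$$\mu_{\xi_c}\{B_c(\beta)\le e^M\}\le Ce^M\,G_{c,\beta}[\psi].$$

*If $c$ is twisting along $\beta$, then also $\int z\,d\mu_{\xi_c}\le C\,g_c[\psi]$.*

*Proof.* Write $G=G_{c,\beta}$. If $\beta$ is a loop, let $j$ run over the corners between its ends. Otherwise, let $j$ run over the corners between its far end and the boundary, on the side of $c$. We claim that

$$G^{-1}\le\sum_jh_j^{2u_\beta}.$$

For a loop, this follows from $e^{\ell_\beta/2}\le t_\beta$. In the other case it is an equality, by (2.1) for the leaf and the invariance of $w^{2u_\beta}$ under flips.

Put $y_j=2u_\beta+\log h_j+\log h_c$. On the set $\Omega=\{B_c(\beta)\le e^M\}$, every $y_j$ is at most $M$. Let $f\in L^2(\Omega)$ have compact support, and put $\eta=\int f(X)e_X\,dX$. Then

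$$|\langle\xi_c,\eta\rangle|^2\le G[\psi]\cdot G^{-1}[h_c^{1/2}\eta]\le G[\psi]\sum_j\|e^{y_j/2}\eta\|^2.$$

By (2.6) and the Gaussian tail bound, the Husimi measure of $e^{y_j/2}\zeta$ gives $\{y_j\le M\}$ mass at most $Ce^M\|\zeta\|^2$. By duality, $\|e^{y_j/2}\eta\|^2\le Ce^M\|f\|^2$. Taking the supremum over $\|f\|=1$ proves the first claim.

For the second, use $z\le\sum_jh_j/h_c$, where $j$ now runs over the middle corners. By (2.6), the integral of each term is at most $C\|(h_j/h_c)^{1/2}\xi_c\|^2=C\,h_j[\psi]$. ∎

*Proof of Theorem 1.2.* From now on $C$ may depend on $N$, but it does not depend on $M$. We write $V_n,r_n,z_n$ for values at $(c_n,X_n)$.

Fix an integer $M\ge2$. Call $n$ *exceptional* if $c_n$ has age at most $N$ and one of its sides has $B_{c_n}\le e^M$ at $X_n$. By Lemmas 3.2 and 3.3, each term of the identity occurs as $G_{c,\beta}$ for only boundedly many vertices of age at most $N$. So by Lemma 6.3 and (4.2), the expected number of exceptional times is at most $Ce^M$. Almost surely, there are finitely many.

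Let $t_j$ be the time just after the $j$-th turn. The $j$-th *block* consists of the times $t_j\le n<t_{j+1}$; it runs to the end of the branch if there is no further turn. All its corners have as a side the arc $\beta$ kept by that turn. Let $Z_j$ be the sum of $\nu_n$ over the block. If the block is twisting along $\beta$, add to $Z_j$ the sum of $z_n$ over its times $n\ge t_j+j_0$. Set $Z_j=0$ if there is no $j$-th turn. We claim that

$$\mathbb E[Z_j]\le C.\tag{6.3}$$

Restrict to the event $c_{t_j}=c$. The steps of age less than $N$ contribute at most $CN\,\mathbb P(c)$. The later steps contribute at most $C\,\mathbb P(c)$, because the corners $c_\alpha$ in Lemma 6.2(2) are disjoint subcorners of $c$. The terms $z_n$ contribute at most $Cj_0\,\mathbb P(c)$, by Lemma 6.3 and the telescoping bound of Lemma 3.3(3). The possible values of $c_{t_j}$ are disjoint corners, so summing over them proves (6.3).

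Now suppose that $t_{j+1}$ exists and that no time in $[t_j,t_{j+1}]$ is exceptional. We claim that

$$V_{t_{j+1}}\le V_{t_j}-M+C(1+Z_j).\tag{6.4}$$

Put $t=t_j$ and $s=t_{j+1}-1$. For a step of age less than $N$, apply Lemma 5.1 at $X_{n+1}$ and use the Lipschitz property of $V$. This gives

$$V_{n+1}\le V_n-b_{n+1}+C(1+\nu_n),\tag{6.5}$$

where $b_{n+1}\ge M$ is the value of $\log B_{c_{n+1}}$ on the kept side. If $s<t+N$, summing (6.5) proves (6.4).

Suppose instead that $s\ge t+N$, so that the block is twisting. Choose $n'\equiv s\pmod m$ with $t+N-m<n'\le t+N$, and identify $T_s$ with $T_{n'}$ by a power of $D$. Modulo $\mathbb Rk$, the compositions of the maps $L_\beta$ are periodic, so they amplify errors by at most a bounded factor. Hence

$$\operatorname{dist}(X_s-X_{n'},\mathbb Rk)\le CZ_j.$$

The functions $U$ and $r$ are Lipschitz and invariant along $k$, and $z_s,z_{n'}\le Z_j$. Apply Lemma 5.2(2) at $F^{-1}X_{s+1}$ and Lemma 5.2(1) at $X_{n'}$. We obtain

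$$V_{s+1}\le V_{n'}-M+2C_0|r_{n'}|+C(1+Z_j).\tag{6.6}$$

It remains to absorb the term $|r_{n'}|$. For a twisting corner,

$$B_c(\beta)=1+a^2+a^2g_c/h_c.$$

If $r_{n'}<0$, the bound $B_{c_{n'}}(\beta)\ge3$ forces $2|r_{n'}|\le z_{n'}\le Z_j$.

The same formula gives $b_n\ge2r_n\ge2r_{n'}-CZ_j$ for $t<n\le n'$. Summing (6.5) over these steps yields

$$V_{n'}\le V_t-2(N-m)\max(r_{n'},0)+C(1+Z_j).$$

Since $N-m>C_0$, combining this with (6.6) proves (6.4) for either sign of $r_{n'}$.

On the event that there are infinitely many turns, (6.4) holds almost surely for all large $j$. As $V\ge0$, it follows that

$$\liminf_{J\to\infty}\frac1J\sum_{j\le J}Z_j\ge\frac MC-1.$$

This holds for every integer $M\ge2$, so the lower limit is almost surely infinite on that event. But by (6.3) and Fatou's lemma, the lower limit has finite expectation. The event therefore has probability zero. ∎

*Proof of Theorem 1.1.* By Theorem 1.2, the total mass $W_p[\psi]$ is carried by the finite branches and by the infinite branches with finitely many turns. The finite branches give the sum over $\mathcal T_p$. By Proposition 4.1, the others give the sum over $\mathcal L_p$. ∎

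## 7. Relation to Mirzakhani's integration formula

Mirzakhani uses McShane's identity as a partition of unity. It converts an integral over moduli space into integrals over the covers associated to the stabilizers of the gaps. Theorem 1.1 says that $\sum_g\Pi_g=1$ in the strong topology, and it can be used in the same way.

*Proof of Corollary 1.3.* Let $\mathcal A$ be a set of disjoint arcs containing the boundary arcs, and let $\Gamma_{\mathcal A}$ be the subgroup fixing each of them. We show by downward induction on $|\mathcal A|$ that the restriction of $\pi$ to $\Gamma_{\mathcal A}$ embeds in a multiple of the regular representation with the same multiplier. If $\mathcal A$ is a triangulation, then $\Gamma_{\mathcal A}$ is trivial.

Otherwise, choose an angle of a complementary region that is not a triangle, and let $w$ be its width. Let $\mathcal S$ be the nonempty set of corners in this angle that belong to triangles of the region and have their base in $\mathcal A$. Applying §3 to the region gives $\sum_{c\in\mathcal S}h_c\le w$. So

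$$\psi\longmapsto\big(h_c^{1/2}w^{-1/2}\psi\big)_{c\in\mathcal S}$$

is a bounded injective $\Gamma_{\mathcal A}$-equivariant map from $\mathcal H$ to $\bigoplus_{\mathcal S}\mathcal H$. Its polar part is an equivariant isometry. The target is a sum of representations induced from groups $\Gamma_{\mathcal A'}$ with $\mathcal A'\supsetneq\mathcal A$. This completes the induction.

Compress to $\mathcal H$ the projection onto the identity coordinate of the regular representation. This gives a positive operator $\chi$ whose $\Gamma$-conjugates sum to $1$, and we define $\operatorname{Tr}_\Gamma(A)=\operatorname{Tr}(\chi^{1/2}A\chi^{1/2})$. If $A$ is the sum of the conjugates of a positive operator $A_0$, exchanging the sum and the trace gives $\operatorname{Tr}_\Gamma(A)=\operatorname{Tr}(A_0)$. In particular, the definition does not depend on $\chi$. The same construction applies to each $\Gamma_g$ and gives operators $\chi_g$.

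By Theorem 1.1, the $\Gamma$-conjugates of $\sum_{[g]}\Pi_g^{1/2}\chi_g\Pi_g^{1/2}$ sum to $1$. Taking this operator as $\chi$ gives the formula. ∎
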